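\documentclass[11pt]{article}
\title{Rank and Additivity of Satellite Operators with Non-Vanishing Milnor Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Chat}{\widehat{\mathcal{C}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\ind}{\operatorname{ind}}
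\newcommand{\ii}{\mathbf{i}}

\begin{document}
\maketitle

\begin{abstract}
A pattern and the meridian of its solid torus form a two-component link, whose first Milnor invariant is the winding number. We show that if any Milnor invariant of this link is non-zero, then the image of the satellite operator spans a subgroup of infinite rank in the smooth concordance group. If the winding number is zero, we also show that the operator is not a homomorphism. This proves a conjecture of Hedden and Pinz\'on-Caicedo for all such patterns, and a conjecture of Hedden for those of winding number zero. We further show that the $1/n$ surgeries on an algebraically split link with a non-zero Milnor invariant span a subgroup of infinite rank in the homology cobordism group. The proofs use $SU(N)$ instantons on orbifolds, for all $N$.
\end{abstract}

\section{Introduction}

In this paper, we use the Milnor invariants of a pattern to study the map it induces on the smooth concordance group $\cC$. For a pattern $P\subset S^1\times D^2$ and a knot $K$, write $P_n(K)$ for the $n$-twisted satellite and $P(K)=P_0(K)$. The pattern is recorded by the link $L_P=P(U)\cup c$ in $S^3$, where $U$ is the unknot and $c$ is the meridian of the solid torus. The linking number of $L_P$ is the winding number of $P$, and the other Milnor invariants of $L_P$ can be viewed as higher order winding numbers. We say that $P$ has \emph{infinite rank} if its image spans a subgroup of $\cC$ of infinite rank.

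In \cite{Levine}, Levine showed that the Mazur pattern does not act surjectively on $\cC$. In \cite{Bodish}, Bodish extended this to the twisted generalized Mazur patterns by computing $\tau$ and $\epsilon$ of their satellites. Such computations describe the action of one family of patterns at a time. For arbitrary patterns, the expected picture is given by two conjectures stated in \cite{HPC}. The first, due to Hedden and Pinz\'on-Caicedo, is that every non-constant satellite operator has infinite rank. The second, due to Hedden, is that the only homomorphisms induced by patterns are the zero map, the identity and reversal.

For non-zero winding number, the first conjecture follows from the satellite formula for signatures. Winding number zero is much harder. For example, if $P(U)$ is also unknotted, then every $P(K)$ has trivial Alexander polynomial and so is topologically slice \cite{FQ}. Hedden and Kirk proved that Whitehead doubling has infinite rank \cite{HK}. Hedden and Pinz\'on-Caicedo proved the same for every winding number zero pattern such that the two lifts of $c$ to the double branched cover of $P(U)$ have non-zero linking number \cite{HPC}. See \cite{DHMS} for a Heegaard Floer approach.

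The second conjecture has been studied with Casson--Gordon signatures \cite{Miller} and with $\tau$ \cite{CZZ,Eldridge}. Lidman, Miller and Pinz\'on-Caicedo proved it when the linking numbers of the lifts of $c$ to a prime power branched cover all have the same sign and are not all zero \cite{LMP}. See also \cite{JKM}.

In this work, we replace these linking number conditions in winding number zero by the non-vanishing of an arbitrary Milnor invariant of $L_P$. There is no restriction on its length or its sign, or on the knot type of $P(U)$.

\subsection{Statement of Results}

Let $D_n$ be the double twist knot obtained from one component of the Borromean rings by $1/n$ surgery on each of the other two. This one family of companions works for all of our patterns.

\begin{theorem}\label{rank}
Let $P$ be a pattern such that some Milnor invariant of $L_P$ is non-zero. Then the knots $P(D_n)$, $n\in\Z$, span a subgroup of $\cC$ of infinite rank.
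\end{theorem}

\begin{theorem}\label{additive}
Let $P$ be a pattern of winding number zero such that some Milnor invariant of $L_P$ is non-zero. Then $P:\cC\to\cC$ is not a homomorphism. In fact, the classes
$$P(K\#K')-P(K)-P(K'),$$
as $K$ and $K'$ range over all knots, span a subgroup of infinite rank.
\end{theorem}

Theorem \ref{rank} recovers the criterion of \cite{HPC}, and Theorem \ref{additive} recovers the winding number zero case of the criterion of \cite{LMP} without its sign condition. Both theorems also apply to patterns for which the linking numbers vanish in every cyclic branched cover (see Section \ref{comparison}). The following special case is easy to check in examples.

\begin{corollary}\label{alexander}
Suppose that the two-variable Alexander polynomial of $L_P$ is non-zero, as holds when $L_P$ is fibered, or is alternating and non-split. Then $P$ has infinite rank, and if $P$ has winding number zero it is not a homomorphism.
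\end{corollary}

A pattern with $L_P$ split is constant. So the conjecture of Hedden and Pinz\'on-Caicedo holds whenever $L_P$ is alternating. This includes all $(1,1)$-unknot patterns, the class in which \cite{Bodish} works, since their links are two-bridge.

Recall that the $1/n$ surgeries on a non-trivial torus knot span a subgroup of infinite rank in the homology cobordism group $\Theta^3_\Z$ \cite{Furuta,FS90}. This was extended to many other knots in \cite{NST}. For links, Gorsky, Lidman, Liu and Moore related the triple linking number to $d$-invariants of surgeries \cite{GLLM}. We show

\begin{theorem}\label{surgery}
Let $L\subset S^3$ be a link with vanishing linking numbers and some non-zero Milnor invariant. Then the homology spheres $S^3_{1/n,\dots,1/n}(L)$, $n\in\Z$, span a subgroup of $\Theta^3_\Z$ of infinite rank.
\end{theorem}

These results come from one statement. Let $\Chat$ be the group of pairs $(Y,K)$, with $K$ a knot in an integer homology sphere $Y$, modulo concordance in integer homology cobordisms. Following the order relations of \cite{CG,CHH}, write $(Y',K')\preceq(Y,K)$ if there is a cobordism $W$ from $Y$ to $Y'$ with $H_1(W;\Z)=0$ and $b^+(W)=0$, containing a smooth annulus from $K$ to $K'$ that is zero in $H_2(W,\partial W)$. This is a preorder on $\Chat$. It is preserved by addition and reversed by negation.

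\begin{definition}
For a subgroup $H\subset\Chat$, let $\overline H$ be the set of $x\in\Chat$ such that $h_-\preceq ax\preceq h_+$ for some integer $a\geq1$ and some $h_\pm\in H$. A subset of $\Chat$ is \emph{bounded} if it lies in $\overline H$ for some finitely generated $H$.
\end{definition}

Note that $\overline H$ is a subgroup, and that every subgroup of finite rank is bounded.

\begin{theorem}\label{main}
Let $L=L_0\cup L_1\cup\dots\cup L_k\subset S^3$ be a link with vanishing linking numbers. Let $L(n)\in\Chat$ be the class of $L_0$ in the result of $1/n$ surgery on each of $L_1,\dots,L_k$. If $\{L(n):n\in\Z\}$ is bounded, then all Milnor invariants of $L$ vanish.
\end{theorem}

To prove this, we build from a bounded family a sequence of negative definite orbifolds. They all contain a fixed copy of the link exterior, and they carry reducible instantons whose energy tends to zero. An equivariant degree argument produces instantons with prescribed holonomy around the meridians. These converge to unitary representations of the link group that kill the longitudes of $L_1,\dots,L_k$, and there are enough such representations to force the Milnor invariants to vanish.

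The use of reducible instantons of small energy on orbifolds is due to Fintushel and Stern and to Furuta \cite{FS85,Furuta}, and it also underlies \cite{HK,HPC}. Those arguments count the ends of a moduli space. Ours instead maps a moduli space onto a product of flag manifolds, in the spirit of the theorem of Gerstenhaber and Rothaus on equations over unitary groups \cite{GR}.

We do not prove either conjecture in full. Our results say nothing about patterns whose Milnor invariants all vanish, such as iterated Whitehead patterns, or about additivity when the winding number is non-zero.

\section{Background}

In this section we collect what we need about Milnor invariants and instantons, and prove a lemma on equivariant degrees.

\subsection{Milnor Invariants and Unitary Representations}\label{milnor}

Let $L=L_0\cup\dots\cup L_k$ be a link with group $G$, and choose based meridians $\mu_i$ and longitudes $\lambda_i$. Let $F$ be the free group on the $\mu_i$. Write $G_q$ for the lower central series, with $G_1=G$, and $G_\omega=\bigcap_qG_q$. The maps $F_q/F_{q+1}\to G_q/G_{q+1}$ are onto.

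By \cite{Milnor}, all the invariants $\bar\mu(I)$ vanish if and only if every $\lambda_i$ lies in $G_\omega$, and in that case $F/F_q\cong G/G_q$ for all $q$. It is enough to check that $\lambda_i\in G_\omega$ for $i\geq1$. Indeed, a shortest $I$ with $\bar\mu(I)\neq0$ contains two different indices. By cyclic symmetry we may assume that it ends in some $i\geq1$, and then $\lambda_i\notin G_{|I|}$.

Fix a finite set of generators $\gamma_j$ of $G$. For $\rho:G\to SU(N)$, put $|\rho|=\max_j\|\rho(\gamma_j)-1\|$, using the operator norm.

\begin{lemma}\label{small}
\begin{enumerate}
\item For each $g\in G_q$ there is a constant $C_g$ with $\|\rho(g)-1\|\leq C_g|\rho|^q$ for all $\rho$.
\item There is a constant $C\geq1$ such that, if $\rho$ is abelian or $|\rho|\leq1/(2C)$, then $|\rho|\leq2C\max_i\|\rho(\mu_i)-1\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Unitary matrices satisfy $\|ab-1\|\leq\|a-1\|+\|b-1\|$ and $\|[a,b]-1\|\leq2\|a-1\|\|b-1\|$. This gives (1). Each $\gamma_j$ is a word in the meridians times an element of $G_2$. Hence $|\rho|\leq C(\max_i\|\rho(\mu_i)-1\|+|\rho|^2)$ for some $C$, and the last term can be omitted if $\rho$ is abelian. This gives (2).
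\end{proof}

\subsection{Instantons on Orbifolds}\label{gauge}

Let $X$ be a connected oriented Riemannian $4$-orbifold with cyclic local groups and finitely many cylindrical ends $[0,\infty)\times Y$, where $b_1(Y)=0$. Let $E$ be an orbifold $SU(N)$ bundle over $X$. Suppose each end carries a flat connection $\theta$ that is \emph{non-degenerate}, meaning that $H^1(Y;\operatorname{ad}\theta)=0$. An \emph{instanton} is a connection with $F_A^+=0$, and its \emph{energy} is $\kappa(A)=\frac1{8\pi^2}\int\operatorname{tr}(F_A\wedge F_A)\geq0$.

We use three standard facts. For manifolds, see \cite[Chapter 4]{DK} and \cite[Chapters 3--5]{Donaldson}. The same proofs apply to orbifolds by working equivariantly in charts. See \cite{FS85} for isolated singular points, and \cite{KM} for singularities along a surface with general structure group. We will not need any transversality or gluing theorem.

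\begin{itemize}
\item[(G1)] Fix a smooth point $x_0$ and a small positive exponential weight. Consider the connections that differ from $\theta$ on the ends by a form in weighted $L^2_3$. Let $\cB$ be their quotient by the gauge transformations $g$ with $\nabla g$ in weighted $L^2_3$ and $g(x_0)=1$. Then $\cB$ is a connected Hilbert manifold on which $\kappa$ is constant, and $f(A)=F_A^+$ is a Fredholm section of a Hilbert bundle. At a zero,
$$\ker Df\cong H^1_A\oplus\big(\su(N)/H^0_A\big),\qquad\operatorname{coker}Df\cong H^2_A,$$
where $H^*_A$ is the cohomology of the deformation complex. A trivial real summand of $\operatorname{ad}A$ contributes $\R$, $H^1(X;\R)$ and $H^+(X;\R)$ to $H^0_A$, $H^1_A$ and $H^2_A$. For a summand that is a complex line bundle $\Lambda$, acyclic on the ends, the contribution to $\dim_\C H^1_A-\dim_\C H^0_A-\dim_\C H^2_A$ is the $L^2$ index $\ind(\Lambda)$ of $d^*+d^+$ coupled to $\Lambda$.

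\item[(G2)] Suppose the local groups of a Riemannian $4$-orbifold have order at most $o$. A sequence of instantons whose energies are bounded by a constant less than $1/o$ has a subsequence that converges smoothly on compact subsets of the interior, after gauge transformations. This is Uhlenbeck's theorem, since a bubble has energy at least $1$ in an orbifold chart.

\item[(G3)] There is $\kappa_0>0$, depending only on $(Y,\theta)$, such that the instantons on $[0,\infty)\times Y$ with limit $\theta$ and energy less than $\kappa_0$ satisfy uniform exponential decay estimates on $[2,\infty)\times Y$, in a suitable gauge. Indeed, small energy forces every slice with $t\geq1$ to be close to a flat connection. Since $\theta$ is isolated among flat connections, all these slices are close to $\theta$, and the estimates of \cite[Section 4.2]{Donaldson} apply.
\end{itemize}

\subsection{An Equivariant Degree}

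The next lemma combines the usual finite-dimensional reduction of a Fredholm section with the localization formula in mod $2$ equivariant cohomology, for which see \cite{AP}.

\begin{lemma}\label{degree}
Let $\Gamma=(\Z/2)^N$ act smoothly on a Hilbert bundle over a Hilbert manifold $\cU$, and on a closed connected manifold $\cP$. Let $f$ be an equivariant Fredholm section of index $\dim\cP$ with compact zero set $\cZ$, and let $\Phi:\cU\to\cP$ be smooth and equivariant. Let $v$ be an isolated fixed point of $\cP$. Suppose that $\cZ\cap\Phi^{-1}(v)$ contains exactly one fixed point $a$, and that $Df_a$ is an isomorphism on $\Gamma$-invariant subspaces. Then $\Phi(\cZ)=\cP$.
\end{lemma}

\begin{proof}
Since $\cZ$ is compact, there is a finite-dimensional space $V$ of smooth sections that spans $\operatorname{coker}Df$ at every point of $\cZ$. After adding translates, we may assume $V$ is $\Gamma$-invariant. A small invariant neighborhood $B$ of $\cZ\times\{0\}$ in $\{(x,\eta)\in\cU\times V:f(x)=\eta(x)\}$ is a manifold of dimension $\dim V+\dim\cP$. Define
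$$\Psi:B\to V\times\cP,\qquad\Psi(x,\eta)=(\eta,\Phi(x)).$$
The preimage of $\{0\}\times\cP$ is the compact set $\cZ$. So the mod $2$ degree of $\Psi$ over $(0,y)$ is defined and independent of $y\in\cP$. It is enough to show that it is non-zero.

Let $\beta$ be the mod $2$ equivariant Thom class of the point $(0,v)$. The class $\Psi^*\beta$ has compact support, and the degree is
$$\int_B\Psi^*\beta=\int_{B^\Gamma}\frac{\Psi^*\beta}{e(\nu)},$$
where $e(\nu)$ is the equivariant Euler class of the normal bundle of $B^\Gamma$. Let $\nu'$ be the normal space to $(V\times\cP)^\Gamma$ at $(0,v)$. The restriction of $\beta$ to the fixed set is $e(\nu')$ times the Thom class of $(0,v)$ in $V^\Gamma\times\{v\}$. By hypothesis, $(a,0)$ is the only point of $B^\Gamma$ over $(0,v)$, and the map of fixed sets is a local diffeomorphism there. Hence the degree equals $e(\nu')/e(\nu_a)$. Both classes are products of non-zero linear forms in the polynomial ring $H^*(B\Gamma;\Z/2)$, so the degree is non-zero.
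\end{proof}

\section{Orbifold Cobordisms Between Surgeries}\label{cobordisms}

In this section we construct a negative definite orbifold cobordism from $L(n)$ to $L(-n)$, and find line bundles of small energy on it. Smooth definite cobordisms between surgeries appear in \cite{OS}. Allowing singular points is what makes the small energy possible.

Let $L$ be as in Theorem \ref{main}. Let $M$ be the exterior of $L_1\cup\dots\cup L_k$, so that $L_0\subset M$. For a primitive vector $s=(u,v)$, let $M(s)$ be the result of filling the $i$th boundary torus along $u\mu_i+v\lambda_i$ for every $i$.

\subsection{The Cobordisms $T(\mathbf s)$}

Let $\mathbf s=(s_0,\dots,s_m)$ be primitive vectors $s_j=(u_j,v_j)$ with $u_j>0$, such that $t_j=v_j/u_j$ is strictly decreasing. Consider the toric surface whose fan has a cone spanned by each pair $s_j,s_{j+1}$ \cite{CLS}. It has invariant curves $C_0,\dots,C_m$, of which $C_1,\dots,C_{m-1}$ are compact. Near the point $C_j\cap C_{j+1}$ it is $\C^2/Z_j$, where $Z_j=\Z^2/\langle s_j,s_{j+1}\rangle$ and the lattice point $\alpha s_j+\beta s_{j+1}$ acts by $\operatorname{diag}(e^{2\pi\ii\alpha},e^{2\pi\ii\beta})$. The group $Z_j$ is cyclic of order $d_j=u_ju_{j+1}(t_j-t_{j+1})$, and it acts freely away from the origin.

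Let $Q$ be a compact invariant regular neighborhood of the fixed points and the compact curves. It is a chain of $m$ cones on lens spaces, glued along solid tori with meridians $s_1,\dots,s_{m-1}$. Its boundary is the union of $T^2\times[0,1]$ and two solid tori with meridians $s_0$ and $s_m$. Define
$$T(\mathbf s)=(M\times[0,1])\cup Q_1\cup\dots\cup Q_k.$$
Here $Q_i$ is a copy of $Q$, glued along $T^2\times[0,1]$ so that $(1,0)$ and $(0,1)$ correspond to $\mu_i$ and $\lambda_i$. We orient $T(\mathbf s)$ by the complex orientations of the $Q_i$. The rational homology spheres $M(s_j)$ cut it into pieces $T_0,\dots,T_{m-1}$.

Since the linking numbers vanish, $\lambda_i$ bounds a surface $\Sigma_i\subset M\setminus L_0$. Capping it off with the cone on $\lambda_i$ gives a class $\Sigma_{ij}\in H_2(T_j;\Q)$.

\begin{lemma}\label{definite}
The classes $\Sigma_{ij}$ form an orthogonal basis of $H_2(T(\mathbf s);\Q)$, and
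$$\Sigma_{ij}\cdot\Sigma_{ij}=-\frac1{t_j-t_{j+1}}.$$
They are disjoint from the annulus $L_0\times[0,1]$. If $u_0=1$, then the smooth part of $T(\mathbf s)$ has trivial first homology.
\end{lemma}

\begin{proof}
The piece $T_j$ is homotopy equivalent to $M$ with each boundary torus coned off. So $H_2(T_j;\Q)=H_2(M,\partial M;\Q)$ has basis $\Sigma_{1j},\dots,\Sigma_{kj}$. Placing the surfaces at different levels of $M\times[0,1]$ shows that different classes are orthogonal. It also shows that $\Sigma_{ij}\cdot\Sigma_{ij}$ is the linking number of two parallel copies of $\lambda_i$ in $S^3/Z_j$. We have
\begin{equation}\label{lambda}
(0,1)=\frac{u_{j+1}}{d_j}\,s_j-\frac{u_j}{d_j}\,s_{j+1},
\end{equation}
so the preimage of $\lambda_i$ in $S^3$ is a $(u_{j+1},-u_j)$ torus link. The linking number is therefore $-u_ju_{j+1}/d_j$, as claimed.

The first homology of the smooth part is the quotient of $H_1(M)$ by the classes $u_j\mu_i+v_j\lambda_i=u_j\mu_i$. This is zero when $u_0=1$.
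\end{proof}

Which end of $T(\mathbf s)$ is incoming does not depend on $\mathbf s$. For $\mathbf s=((1,1),(1,0))$ we get the trace of $+1$ surgery, oriented so as to be negative definite. So $T(\mathbf s)$ runs from $M(s_0)$ to $M(s_m)$. For $\mathbf s=((1,n),(1,n-1))$ it is smooth, and Lemma \ref{definite} gives
\begin{equation}\label{monotone}
L(n-1)\preceq L(n)\qquad\text{for all }n\in\Z.
\end{equation}

\subsection{Line Bundles of Small Energy}

From now on, let $p\geq5$ and $n\geq3$, put $\zeta=e^{2\pi\ii/p}$, and let $T=T(\mathbf s)$ for
$$\mathbf s=\big((1,n),\ (p,1),\ (p,-1),\ (1,-n)\big).$$
The local groups have orders $pn-1$, $2p$ and $pn-1$. The middle piece $T_1$ does not depend on $n$. Let $z_i$ be the singular point in $Q_i\cap T_1$. Its local group is generated by $\mu_i$.

Let $\Lambda_i$ be the orbifold line bundle $\cO(C_1+C_2)$ on $Q_i$, extended trivially over the rest of $T$ by means of its canonical section. Since $(1,0)=(s_1+s_2)/2p$, the element $\mu_i$ acts by $\zeta$ on the fiber of $\Lambda_i$ at $z_i$. We first show that products of these bundles minimize the energy, given the actions at the points $z_i$.

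\begin{lemma}\label{minimal}
Let $\ell_1,\dots,\ell_k$ be integers with $\ell_i^2<p$. Let $\Lambda$ be an orbifold line bundle on $T$ such that $\mu_i$ acts by $\zeta^{\ell_i}$ on its fiber at $z_i$, for each $i$. Then
$$-c_1(\Lambda)^2\geq\sum_{i=1}^k\frac{2\ell_i^2}{p(pn-1)},$$
with equality if and only if $c_1(\Lambda)=\sum_i\ell_ic_1(\Lambda_i)$ in $H^2(T;\Q)$.
\end{lemma}

\begin{proof}
Fix $i$. The complement of the curves $C_j$ in $Q_i$ retracts to a torus that bounds a solid torus, so $\Lambda$ has a nowhere zero section on this complement. After multiplying by a map to $S^1$, we may assume that its restriction to $\lambda_i$ extends without zeros over $\Sigma_i$. Let $a_j\in\Z$ be its winding number around $C_j$, and put $h_j=a_j/u_j$. Let $(x_j,y_j)\in\Q^2$ be the linear function with values $a_j$ on $s_j$ and $a_{j+1}$ on $s_{j+1}$.

At $C_j\cap C_{j+1}$, the elements $\mu_i$ and $\lambda_i$ act on $\Lambda$ by $e^{2\pi\ii x_j}$ and $e^{2\pi\ii y_j}$. Also, up to a fixed sign, $\langle c_1(\Lambda),\Sigma_{ij}\rangle$ is the order of vanishing of the section on the cone over $\lambda_i$. By \eqref{lambda}, this is
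$$y_j=\frac{h_j-h_{j+1}}{t_j-t_{j+1}}.$$
By Lemma \ref{definite}, the classes $\Sigma_{i0},\Sigma_{i1},\Sigma_{i2}$ therefore contribute
$$\sum_{j=0}^2(t_j-t_{j+1})y_j^2=\frac{(h_0-h_1)^2+(h_2-h_3)^2}{n-1/p}+\frac2p\,y_1^2$$
to $-c_1(\Lambda)^2$. The hypothesis at $z_i$ says that $x_1\in\ell_i/p+\Z$ and $y_1\in\Z$.

If $y_1\neq0$, the contribution is at least $2/p$, which is strictly more than $2\ell_i^2/(p(pn-1))$. If $y_1=0$, then $h_1=h_2=x_1$, while $h_0$ and $h_3$ are integers. Since $|\ell_i|<p/2$, the contribution is at least $2\ell_i^2/(p(pn-1))$, with equality exactly when $h_1-h_0=h_2-h_3=\ell_i/p$. These are the values for $\bigotimes_i\Lambda_i^{\ell_i}$, for which $(a_j)=(0,\ell_i,\ell_i,0)$.
\end{proof}

Next we compute the local contribution of $\Lambda_i$ to the index. Let $\overline Q$ be the closed toric orbifold obtained by adding the ray $s_4=(-1,0)$ to complete the fan.

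\begin{lemma}\label{localindex}
If $0<|e|<p/2$, then $\ind\big(\cO(e(C_1+C_2))\big)-\ind(\cO)=1$ on $\overline Q$.
\end{lemma}

\begin{proof}
On a complex surface, the symbol of $d^*+d^+$ is the sum of the symbol of the Dolbeault operator $\Omega^{0,1}\to\Omega^{0,0}\oplus\Omega^{0,2}$ and its conjugate. So $\ind(\Lambda)=-\chi(\Lambda)-\chi(\Lambda^{-1})$. It is enough to show that $\chi(\cO(e(C_1+C_2)))$ is $1$ for $0\leq e<p/2$ and $0$ for $-p/2<e<0$.

We use \cite[Theorem 9.1.3]{CLS}. Given $(x,y)\in\Z^2$, label the vertices $s_0,\dots,s_4$ of a pentagon by
$$x+ny,\qquad px+y+e,\qquad px-y+e,\qquad x-ny,\qquad-x.$$
The part of $H^j(\overline Q;\cO(e(C_1+C_2)))$ of weight $(x,y)$ is $\widetilde H^{j-1}(V)$, where $V$ is the subcomplex spanned by the vertices with negative labels. So a weight contributes $1$ to $\chi$ if $V$ is empty, and $0$ if $V$ is contractible.

If $x>0$, then $s_4$ is negative, and $s_1$ and $s_2$ are not both negative. If $s_1$ is negative then $y<-x$, so $s_0$ is negative. The same holds for $s_2$ and $s_3$. Hence $V$ is contractible. If $x<0$, the same argument applies to the non-negative vertices, and again $V$ is contractible.

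If $x=0$ and $y>0$, then $s_3$ is negative, $s_0$ and $s_4$ are not, and $s_2$ is negative whenever $s_1$ is. So $V$ is contractible, and the case $x=0$, $y<0$ is symmetric. Finally, for the weight $(0,0)$, the complex $V$ is empty if $e\geq0$ and is an edge if $e<0$.
\end{proof}

\section{Instantons and Representations of the Link Group}

In this section we prove Theorems \ref{main} and \ref{surgery}. Let $G$ be the group of the whole link $L$. The main step is the following.

\begin{proposition}\label{reps}
Suppose $\{L(n)\}$ is bounded. Let $N\geq2$, and let each of $\xi_0,\dots,\xi_k\in\su(N)$ have distinct eigenvalues lying in $2\pi\ii\Z$. Then for all large $p$ there is a representation $\rho_p:G\to SU(N)$ such that
$$\rho_p(\mu_i)=\exp(\xi_i/p)\ \ (i\geq0),\qquad\rho_p(\lambda_i)=1\ \ (i\geq1),\qquad|\rho_p|=O(1/p).$$
\end{proposition}

\subsection{The Orbifolds $X_n$}

Suppose $\{L(n)\}\subset\overline H$ with $H$ finitely generated. We may assume $L(0)\in H$. If $n>0$ and $aL(n)\preceq h_+$, then \eqref{monotone} gives $L(n)\preceq h_+-(a-1)L(0)$. In the same way, $L(-n)$ is bounded below by an element of $H$. So there is a finite set $\cR$ of pairs, closed under orientation reversal, such that for every $n>0$
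$$L(n)\preceq R^+_n\qquad\text{and}\qquad R^-_n\preceq L(-n),$$
where $R_n^\pm$ are non-empty connected sums of members of $\cR$. The number of summands may grow with $n$.

Let $2\pi\ii\ell_{i1},\dots,2\pi\ii\ell_{iN}$ be the eigenvalues of $\xi_i$, and put $\ell=\max|\ell_{ir}|$ and
$$g_i=\operatorname{diag}(\zeta^{\ell_{i1}},\dots,\zeta^{\ell_{iN}})\in SU(N).$$
Let $C$ be the constant of Lemma \ref{small}, and put $\varepsilon=1/(2C)$. Fix any $p$ so large that:
\begin{itemize}
\item[(P1)] $p>\sum_{i,r}\ell_{ir}^2$ and $p>4\ell$;
\item[(P2)] for each knot in $\cR$ and $0<|e|\leq2\ell$, the Alexander polynomial is non-zero at $\zeta^e$ and the Levine--Tristram signature is zero at $\zeta^e$;
\item[(P3)] $2C\|g_i-1\|<\varepsilon$ for all $i$.
\end{itemize}
Condition (P2) holds for large $p$ because $\cR$ is finite and $\zeta^e\to1$. We keep $p$ fixed and let $n\to\infty$.

Stack the cobordism from $R_n^+$ to $L(n)$, the cobordism $T$, and the cobordism from $L(-n)$ to $R^-_n$. At each end, attach the standard cobordism of pairs between a connected sum and the disjoint union of its summands. The result is a compact orbifold $X_n^0$ containing a connected planar surface $S$. Each boundary component of $(X_n^0,S)$ belongs to $\cR$.

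By Lemma \ref{definite} and Mayer--Vietoris, $X_n^0$ is negative definite, its smooth part has trivial first homology, and $S$ has zero intersection with every class in $H_2(X_n^0;\Q)$. This has two consequences. First, an orbifold line bundle on $X_n^0$ is determined by its rational Chern class. Second, the complement of $S$ in the smooth part has first homology $\Z$, generated by $\mu_0$.

Let $X_n$ be the orbifold obtained by giving $S$ the cone angle $2\pi/p$ and attaching cylindrical ends. Choose its metric so that the metrics on the ends come from a fixed finite list, and so that the metric on $T_1$ does not depend on $n$. From here on, $T_1$ carries the orbifold structure of $X_n$. Its orbifold fundamental group is
\begin{equation}\label{group}
G\big/\big\langle\!\big\langle\,\mu_0^p,\ \mu_i^p\lambda_i,\ \mu_i^p\lambda_i^{-1}\ :\ 1\leq i\leq k\,\big\rangle\!\big\rangle.
\end{equation}

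Let $\Lambda_0$ be the flat line bundle on $X_n$ with holonomy $\zeta$ around $\mu_0$. It is trivial on each $Q_i$, because $\lambda_i$ and $\mu_i+n\lambda_i$ are null-homologous in the complement of $S$. Extend $\Lambda_1,\dots,\Lambda_k$ trivially over $X_n$, and define
$$E=E_1\oplus\dots\oplus E_N,\qquad E_r=\bigotimes_{i=0}^k\Lambda_i^{\ell_{ir}}.$$
This is an $SU(N)$ bundle, since the $\xi_i$ are traceless. On each end it has a diagonal flat connection with meridional holonomy $g_0$, which is non-degenerate by (P2).

Since $b_1(X_n)=b^+(X_n)=0$, each $E_r$ has an anti-self-dual connection of finite energy, unique up to gauge. Let $A_0$ be their direct sum. By Lemma \ref{minimal}, its energy is
\begin{equation}\label{energy}
\kappa_n=-\frac12\sum_rc_1(E_r)^2=\frac1{p(pn-1)}\sum_{i\geq1}\sum_r\ell_{ir}^2<\frac1{pn-1}.
\end{equation}

\subsection{The Moduli Space}

Choose $x_0$ to be the base point of $G$ in an interior level of $T_1$. Let $\cB_n$ and $f$ be as in (G1), and let $\cZ_n=f^{-1}(0)$. The group $\Gamma\subset U(N)$ of diagonal matrices with entries $\pm1$ acts on $E$, and hence on $\cB_n$, and $f$ is equivariant.

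\begin{lemma}\label{compact}
For large $n$, the space $\cZ_n$ is compact.
\end{lemma}

\begin{proof}
The largest local group of $X_n$ has order $pn-1$. So by \eqref{energy} and (G2), every sequence in $\cZ_n$ has a subsequence that converges on compact sets. The ends come from a fixed finite list and $\kappa_n\to0$, so (G3) applies on every end once $n$ is large. The uniform decay then gives convergence in $\cB_n$.
\end{proof}

\begin{lemma}\label{index}
The index of $f$ is $(k+1)(N^2-N)$. At $A_0$, the derivative $Df$ is an isomorphism on $\Gamma$-invariant subspaces.
\end{lemma}

\begin{proof}
The bundle $\operatorname{ad}A_0$ is the sum of the trivial bundle $\R^{N-1}$ and the line bundles $E_r\otimes E_{r'}^{-1}$ for $r<r'$. The invariant part is $\R^{N-1}$. By (G1), it contributes no kernel and no cokernel, since $b_1=b^+=0$.

Each other summand has the form $\bigotimes_i\Lambda_i^{e_i}$, where $0<|e_i|\leq2\ell<p/2$ for every $i$. We first consider the flat bundle $\Lambda_0^{e_0}$, which is acyclic on the ends by (P2). By Hodge theory and Poincar\'e duality, its index is $-\frac12(\chi'+\sigma')$, where $\chi'$ and $\sigma'$ are the twisted Euler characteristic and signature. These are computed on the $\zeta^{e_0}$-eigenspace of the cohomology of the $p$-fold cover of $X^0_n$ branched along $S$. If $X_n^0$ has $b$ boundary components and second Betti number $b_2$, then
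$$\chi'=\chi(X^0_n)-\chi(S)=(2+b_2-b)-(2-b)=b_2.$$
By the signature formula for cyclic branched covers \cite{Viro,Gilmer}, $\sigma'-\sigma(X_n^0)$ is a multiple of $[S]^2$ plus the sum of the Levine--Tristram signatures at $\zeta^{e_0}$ of the boundary knots. The isolated singular points do not affect this, since the cover is trivial near them. All of these terms vanish, so $\sigma'=-b_2$ and $\ind(\Lambda_0^{e_0})=0$.

Tensoring with $\Lambda_i^{e_i}$, for $i\geq1$, changes the bundle only inside $Q_i$, where $\Lambda_0$ is trivial. By excision \cite[Section 7.1]{DK} and Lemma \ref{localindex}, it raises the index by one. So $\ind(E_r\otimes E_{r'}^{-1})=k$. Adding the corresponding root space of $\su(N)$, as in (G1), we see that each pair $r<r'$ contributes $2(k+1)$ to the real index.
\end{proof}

Let $z_0$ be a point of $S$ in the interior of $T_1$. For $0\leq i\leq k$, join $x_0$ to $z_i$ by an arc in $T_1$ that follows the basing arc of $\mu_i$. The element $\mu_i$ of the local group acts on the fiber of $E$ at $z_i$. Parallel transport by $A$ along the arc turns this action into an element $\Phi_i(A)\in SU(E_{x_0})=SU(N)$, which lies in the conjugacy class $\cP_i$ of $g_i$. This defines a smooth equivariant map
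$$\Phi:\cB_n\to\cP=\cP_0\times\dots\times\cP_k.$$
The eigenvalues of $g_i$ are distinct, so each $\cP_i$ is a full flag manifold. Thus $\dim\cP=(k+1)(N^2-N)$, and $v=\Phi(A_0)=(g_0,\dots,g_k)$ is an isolated fixed point.

\begin{lemma}\label{fixed}
The only fixed point of $\Gamma$ in $\cZ_n\cap\Phi^{-1}(v)$ is $A_0$.
\end{lemma}

\begin{proof}
If $A$ is fixed, its holonomy at $x_0$ commutes with $\Gamma$ and so is diagonal. Hence $A$ is a sum of anti-self-dual connections on line bundles $E_1',\dots,E_N'$, whose fibers at $x_0$ are the coordinate lines. Since $\Phi(A)=v$, the element $\mu_i$ acts by $\zeta^{\ell_{ir}}$ on the fiber of $E'_r$ at $z_i$. In particular, as $S$ is connected, $E_r'\otimes\Lambda_0^{-\ell_{0r}}$ descends to $X^0_n$.

The space $H^2(X_n^0;\Q)$ is negative definite and has $H^2(T;\Q)$ as an orthogonal summand. So Lemma \ref{minimal} gives $-c_1(E'_r)^2\geq-c_1(E_r)^2$, with equality only if the two rational Chern classes agree. Since $A$ has energy $\kappa_n$, equality holds for every $r$. Therefore $E'_r\cong E_r$. The anti-self-dual connection on $E_r$ is unique up to gauge, and we can scale the isomorphism to be the identity at $x_0$. So $A=A_0$ in $\cB_n$.
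\end{proof}

\subsection{The Limit as $n\to\infty$}

\begin{proof}[Proof of Proposition \ref{reps}]
Represent the generators $\gamma_j$ of $G$ by fixed loops in the smooth part of the interior of $T_1$. For $A\in\cB_n$, put $|A|=\max_j\|\operatorname{Hol}_A(\gamma_j)-1\|$. This function is continuous and $\Gamma$-invariant.

Consider any sequence $A_n\in\cZ_n$ with $n\to\infty$. The metric on $T_1$ is fixed and $\kappa_n\to0$. So by (G2), a subsequence converges on the interior of $T_1$ to a flat connection, together with its framing at $x_0$. The holonomy of the limit is a representation $\rho:G\to SU(N)$ that factors through \eqref{group}, and
$$\rho(\mu_i)=\lim\Phi_i(A_n)\in\cP_i,\qquad|\rho|=\lim|A_n|.$$
Since $g_i^p=1$, we also have $\rho(\lambda_i)=1$ for $i\geq1$.

By Lemma \ref{small} and (P3), such a limit cannot have $|\rho|=\varepsilon$, and it has $|\rho|<\varepsilon$ if it is abelian. It follows that, for all large $n$, no $A\in\cZ_n$ has $|A|=\varepsilon$, and the abelian instanton $A_0$ on $X_n$ has $|A_0|<\varepsilon$.

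Let $\cU=\{A\in\cB_n:|A|<\varepsilon\}$. By the previous paragraph and Lemma \ref{compact}, the set $\cZ_n\cap\cU$ is compact and contains $A_0$. Lemmas \ref{index} and \ref{fixed} give the other hypotheses of Lemma \ref{degree}. Hence $\Phi(\cZ_n\cap\cU)=\cP$ for all large $n$.

Choose $A_n\in\cZ_n\cap\cU$ with $\Phi_i(A_n)=\exp(\xi_i/p)$ for every $i$, and let $\rho_p$ be a limit of this sequence. It has the required values on the meridians and longitudes. Since $|\rho_p|\leq\varepsilon$, Lemma \ref{small} gives $|\rho_p|\leq2C\max_i\|\xi_i\|/p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $i\geq1$. By Section \ref{milnor}, it is enough to show that $\lambda_i\in G_q$ for all $q$. We argue by induction on $q$. If $\lambda_i\in G_q$, write
$$\lambda_i=w(\mu_0,\dots,\mu_k)\,g,\qquad w\in F_q,\quad g\in G_{q+1}.$$
Let $\bar w$ be the degree $q$ part of the Magnus expansion of $w$. It is a homogeneous non-commutative polynomial, and it is zero only if $w\in F_{q+1}$.

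Take $\xi_0,\dots,\xi_k$ and $\rho_p$ as in Proposition \ref{reps}. By Lemma \ref{small}, $\rho_p(g)=1+O(p^{-q-1})$. Therefore
$$1=\rho_p(\lambda_i)=1+p^{-q}\,\bar w(\xi_0,\dots,\xi_k)+O(p^{-q-1}).$$
Letting $p\to\infty$ gives $\bar w(\xi_0,\dots,\xi_k)=0$. Rational multiples of such tuples are dense in $\su(N)^{k+1}$. So $\bar w$ vanishes identically on $\su(N)$, and hence on $\mathfrak{sl}_N(\C)$, for every $N$.

Now let the variables act by left multiplication on the free associative algebra modulo terms of degree greater than $q$. These operators are nilpotent, so they are traceless. Evaluating $\bar w$ on them and applying the result to $1$ shows that $\bar w=0$. Thus $\lambda_i\in G_{q+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surgery}]
Add a split unknot $L_0$ to $L$. The resulting classes $L(n)$ are the images of the given homology spheres under the homomorphism $\Theta^3_\Z\to\Chat$, $Y\mapsto(Y,U)$. By Theorem \ref{main} they are not bounded, so they span a subgroup of infinite rank.
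\end{proof}

\section{Satellite Operators}

In this section we prove Theorems \ref{rank} and \ref{additive} and Corollary \ref{alexander}, and compare their hypotheses with the linking number conditions of \cite{HPC,LMP}.

\subsection{Rank}

\begin{lemma}\label{unbounded}
If $P$ has winding number zero and some Milnor invariant of $L_P$ is non-zero, then $\{P(D_n):n\in\Z\}$ is not bounded in $\Chat$.
\end{lemma}

\begin{proof}
Let $L$ consist of $L_0=P(U)$ and the untwisted Bing double $L_1\cup L_2$ of $c$. Its linking numbers vanish. The exterior of $L_1\cup L_2$ in a neighborhood of $c$ is the exterior of the Borromean rings. So $1/n$ surgery on $L_1$ and $L_2$ replaces this neighborhood by the exterior of $D_n$, with the longitude and meridian of $D_n$ glued to the meridian and longitude of $c$. That is, $L(n)=(S^3,P(D_n))$.

By Theorem \ref{main}, it remains to see that $L$ has a non-zero Milnor invariant. This is essentially contained in \cite[Chapter 8]{Cochran}, and we include a short proof. Let $G$ be the group of $L_P$, with meridians $x$ of $P(U)$ and $y$ of $c$, and let $G'$ be the group of $L$. The inclusion $G\to G'$ sends $y$ to a commutator $[a,b]$ of meridians of $L_1$ and $L_2$.

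Suppose all Milnor invariants of $L$ vanish. Passing to pro-nilpotent completions gives maps
$$\widehat F(x,y)\longrightarrow\widehat G\longrightarrow\widehat{G'}=\widehat F(x,a,b).$$
On Magnus expansions, the composite is the substitution $X\mapsto X$, $Y\mapsto AB-BA+\cdots$. This is injective, as one sees by giving $Y$ weight two and looking at terms of lowest weight. The first map is onto, so it is an isomorphism.

If the longitude of $c$ were non-trivial in $\widehat G$, its leading term would be a non-zero Lie polynomial of degree at least two that commutes with $Y$. There is no such polynomial. So this longitude lies in $G_\omega$, and all Milnor invariants of $L_P$ vanish, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
If the winding number $w$ is zero, this follows from Lemma \ref{unbounded}, since subgroups of finite rank are bounded. If $w\neq0$, we use the standard signature argument. By \cite{Litherland},
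$$\sigma_{P(K)}(\omega)=\sigma_{P(U)}(\omega)+\sigma_K(\omega^w).$$
For $n\geq1$, the knot $D_n$ has Alexander polynomial $n^2(t-2+t^{-1})+1$, and its signature function jumps exactly where $|1-\omega|=1/n$. So the functions $\sigma_{D_n}(\omega^w)$ have disjoint non-empty sets of jumps, and the classes $P(D_n)-P(D_0)$, $n\geq1$, are linearly independent.
\end{proof}

\subsection{Additivity}

The point of the next proof is that $\cC$ is generated by knots that are one crossing change away from a slice knot, and a winding number zero operator is bounded on these generators.

\begin{proof}[Proof of Theorem \ref{additive}]
Suppose the classes $P(K\#K')-P(K)-P(K')$ span a subgroup of finite rank. Let $H\subset\Chat$ be generated by a maximal independent set of these classes, together with $P_m(U)$ for $m=0,\pm4$. Then $P$ induces a homomorphism $\cC\to\Chat/\overline H$. We show that this homomorphism is zero, which contradicts Lemma \ref{unbounded}.

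Suppose first that $K$ differs from a slice knot by one crossing change. A crossing change, in either direction, is the result of $-1$ surgery on an unknot whose linking number with the knot is $0$ or $\pm2$. So $(S^3\times[0,1])\#\overline{\C P}{}^2$ contains an annulus from $U$ to $K$, and also one from $K$ to $U$, along each of which the Seifert framings differ by $0$ or $\pm4$.

Trivialize the normal bundle of either annulus so as to give the Seifert framing of $K$, and insert $P\times[0,1]$. The new annulus is null-homologous, because $P$ has winding number zero. Hence
$$P_{m}(U)\preceq P(K)\preceq P_{m'}(U)\qquad\text{for some }m,m'\in\{0,\pm4\},$$
and so $P(K)\in\overline H$.

For an arbitrary knot $K$, choose a sequence of crossing changes $U=K_0,K_1,\dots,K_u=K$. Then $K$ is concordant to the sum of the knots $K_j\#-K_{j-1}$. Each of these is one crossing change away from a slice knot, so $P(K)\in\overline H$.
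\end{proof}

\subsection{Alexander Polynomials and Linking Numbers}\label{comparison}

\begin{proof}[Proof of Corollary \ref{alexander}]
It is well known that a two-component link with vanishing Milnor invariants has zero Alexander polynomial \cite{Hillman}. Indeed, its group has the same nilpotent quotients as a free group, so the completion of its Alexander module at the augmentation ideal is free of rank two. Thus Theorems \ref{rank} and \ref{additive} apply. Fibered links have monic one-variable Alexander polynomial, and non-split alternating links have non-zero determinant.
\end{proof}

Finally, let $P$ have winding number zero, and let $m$ be a power of a prime $r$. Let $\tilde c$ be the $m$-component preimage of $c$ in the $m$-fold cyclic branched cover of $P(U)$.

\begin{lemma}\label{covers}
If all Milnor invariants of $L_P$ vanish, then the lifts of the longitude of $c$ are trivial in every finite $r$-group quotient of the group of $\tilde c$. In particular, the linking numbers of $\tilde c$ are zero.
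\end{lemma}

\begin{proof}
Such a quotient is also a quotient of a normal subgroup of index $m$ in the group $G$ of $L_P$. The intersection of the $G$-conjugates of its kernel is normal in $G$, with index a power of $r$. It therefore contains $G_\omega$, and so contains all conjugates of the longitude. Taking abelian quotients shows that the lifted longitudes are torsion in the homology of the complement of $\tilde c$, which gives the last claim.
\end{proof}

So in winding number zero, the conditions of \cite{HPC} and \cite{LMP} imply ours. To see that the converse fails, start with a two-component unlink $P\cup c$. Perform a $\Delta$-move on $c$ whose three strands lie on three consecutive lifts of $c$ to the infinite cyclic cover of the complement of $P$. Then perform a second $\Delta$-move that undoes the first when $P$ is ignored. By passing its arms through $P$, we arrange that its three strands lie on a single lift.

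Both components of the resulting link are unknotted, so it defines a pattern whose satellites are all topologically slice. Since $\Delta$-moves preserve linking numbers, the linking numbers of $\tilde c$ vanish in every cyclic branched cover. In the $4$-fold cover, however, three consecutive lifts have triple linking number $\pm1$, and this is detected by a finite $2$-group. By Lemma \ref{covers}, some Milnor invariant of $L_P$ is non-zero. So this pattern has infinite rank and is not a homomorphism.

\end{document}
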